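# A Borel–Weil–Bott theorem for the general linear and ortho-symplectic supergroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the composition factors of every cohomology group of every equivariant line bundle on the flag supervarieties $G/B$ of $GL(m|n)$, $SOSp(2m+1|2n)$ and $SOSp(2m|2n)$. The Borel subgroup is arbitrary, and the weight need not be typical, dominant or regular. The multiplicities of a simple module in the various degrees are given by an explicit product over the caps of its diagram. In particular, we obtain the character of each cohomology group and an exact vanishing criterion.

## Introduction

### 1. Background

Two theorems govern the highest weight modules of a complex reductive group. Kazhdan–Lusztig theory gives the irreducible characters, and the Borel–Weil–Bott theorem gives the cohomology of line bundles on the flag variety.

The first has been carried over to the general linear and ortho-symplectic Lie superalgebras. The finite-dimensional characters were found in [Se96, Br03, GS10]. The characters in category $\mathcal O$ were found by Cheng, Lam and Wang [CLW15] for $\mathfrak{gl}(m|n)$. For $\mathfrak{osp}$ they were found by Bao and Wang [BW18] and Bao [Bao17], who let a quantum symmetric pair act on a Fock space by translation functors.

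The second has lagged behind. Penkov [Pe90] proved that Bott's theorem holds for typical weights. For an atypical weight, the cohomology can occupy several degrees, need not be semisimple, and depends on the conjugacy class of the Borel subgroup. It has been computed in the following cases, among others:

- the distinguished Borel subgroups of type I supergroups, sufficiently generic weights, and various cases of defect one (see [Ge00, Co16] and the references there);
- certain bundles with dominant weight on generalized supergrassmannians [Se96, GS10];
- the structure sheaf of super Grassmannians [SS24].

The composition factors of the Euler characteristic are also known [Br03, GS13]. A recent survey is [GN26]. To our knowledge, the individual groups $H^i(G/B,\mathcal L_\mu)$ were not known in general, even for $G=GL(m|n)$ and $i=0$.

### 2. The goal

We compute the multiplicity of every simple module in every group $H^i(G/B,\mathcal L_\mu)$ for the three series above. Simple modules $L(D)$ are indexed by cap diagrams $D$. The main result, Theorem 1.4, says when $L(D)$ occurs, and that in this case

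$$\sum_i\,[H^i(G/B,\mathcal L_\mu):L(D)]\,q^i=q^{\ell(\mu)}\prod_{c\text{ a cap of }D}\phi_c .$$

Here $\ell(\mu)$ is Bott's degree, with each singular root counted as $\frac12$. Each $\phi_c$ is one of $q^{d}$, $q^{-d}$, $q^d+q^{-d}$, with $d=d_c$ explicit. For a typical weight there are no caps, and the formula is Penkov's theorem.

### 3. An overview of the proof

We write the pair $(B,\mu)$ as a word, namely the corresponding standard monomial of the Fock space of [Br03, BW18]. The rank one argument of Demazure [De76] and Penkov shows that letters with different labels can be interchanged without altering the cohomology, up to a shift.

As in [Br03, BS12, GS13], we then remove the caps of $D$ one at a time by translation functors. A translation functor turns a line bundle into an extension of many line bundles, and the difficulty is to control the connecting maps. Two observations do this.

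First, we change the Borel subgroup before each step. For a suitable choice, all but one or two of the line bundles in the extension have no cohomology.

Secondly, the extensions that remain are governed by a splitting theorem (Theorem 3.2). Classes of positive degree in $H^*(G,\mathbb C)$ vanish on every Borel subgroup. Tensoring with the cones of such classes, a device going back to Carlson [Ca84], forces the complexes in question to be direct sums of shifts of a single complex.

### 4. Some open directions

The theorem gives composition factors and characters, but not submodule lattices. We do not treat partial flag supervarieties, the exceptional supergroups, or the series $P(n)$ and $Q(n)$.

### 5. Organization

Chapter 1 sets up the combinatorics and states the main theorem. Chapter 2 computes the effect of reflections and translation functors on line bundles. Chapter 3 proves the splitting theorem. Chapter 4 proves the main theorem and draws some consequences.

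**Convention and notation.** The ground field is $\mathbb C$, and $0\in\mathbb N$. For a complex $X$ we write $q^aX=X[-a]$, allowing formal shifts by $a\in\frac12\mathbb Z$. For $g\in\mathbb N[q^{\pm1/2}]$ we write $g\cdot X$ for the corresponding direct sum of shifts. We write $f\preceq g$ if $g-f\in(1+q)\,\mathbb N[q^{\pm1/2}]$.

## Chapter 1. Words, diagrams and the main theorem

This chapter fixes the labelling of line bundles and of simple modules, recalls the results we quote, and states the main theorem.

### 1.1. Line bundles

Let $G$ be $GL(m|n)$ (type $A$), $SOSp(2m+1|2n)$ (type $B$), or $SOSp(2m|2n)$ with $m\ge1$ (type $D$). Here $SOSp$ is the identity component of $OSp$. Let $V=V_{\bar0}\oplus V_{\bar1}$ be the natural module and $T$ the diagonal torus.

A sequence $\mathbf b$ of $m$ zeros and $n$ ones orders the standard weights as $\varepsilon_1,\dots,\varepsilon_{m+n}$, with $(\varepsilon_i,\varepsilon_j)=(-1)^{b_i}\delta_{ij}$. A root is positive if its first nonzero coordinate is positive. Let $\rho=\rho_{\bar0}-\rho_{\bar1}$ be the Weyl vector. Let $B$ be the Borel subgroup whose nilradical $\mathfrak n$ has the *negative* roots.

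Every Borel subgroup is conjugate to one of these, provided that in type $D$ we also allow the conjugation $\tau$ by a reflection of $V_{\bar0}$. A weight $\mu$ of $T$ always comes together with its sequence $\mathbf b$. We put

$$H^i(\mu)=R^i\operatorname{Ind}_B^G\mathbb C_\mu=H^i(G/B,\mathcal L_\mu).$$

Let $\mathcal F$ be the category of finite-dimensional $G$-modules in which the weight $\sum a_i\varepsilon_i$ has parity $\sum a_ib_i$. It contains every simple module up to parity. It has enough projectives, and these are injective. We freely use transitivity, Frobenius reciprocity and the tensor identity for derived induction.

### 1.2. Words and strings

The *word* of $\mu$ has $m+n$ letters. The $i$th letter is $\mathsf v$ if $b_i=0$ and $\mathsf w$ if $b_i=1$. It carries the *label* $(\mu+\rho,\varepsilon_i)$, written as a subscript. In type $A$ we add a common constant to the labels to make them integers. We identify a weight with its word.

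The set of *vertices* is $\mathbb Z$ in type $A$, $\frac12+\mathbb N$ in type $B$, and $\mathbb N$ in type $D$. A letter with label $a$ lies on the vertex $a$ in type $A$, and on the vertex $|a|$ otherwise.

The *string* $s_x$ at a vertex $x$ consists of the letters with label $x$, read from left to right. In types $B$ and $D$, for $x>0$, these are followed by the letters with label $-x$, read from right to left.

**Definition 1.1.** A word is *alternating* if no string has two equal consecutive letters and, in type $D$, the string $s_0$ does not end in $\mathsf w$.

Each string of an alternating word is one of

$$A_k^+=(\mathsf{vw})^k,\qquad A_k^-=(\mathsf{wv})^k,\qquad C_k=(\mathsf{vw})^k\mathsf v\ \text{ or }\ (\mathsf{wv})^k\mathsf w,$$

where $A_0^\pm=\emptyset$. We say that the vertex $x$ carries $k_x=k$ *pairs*. The *atypicality* of the word is $\sum_xk_x$.

If $s_x=C_k$, we call $x$ a *core vertex* and mark it with the first letter of $s_x$. It is *bare* if $k=0$. The set of marked vertices is the *core* of the word.

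With $\alpha$ running over the positive even roots, put

$$\ell(\mu)=\#\{\alpha:\langle\mu+\rho,\alpha^\vee\rangle<0\}+\tfrac12\,\#\{\alpha:\langle\mu+\rho,\alpha^\vee\rangle=0\}.$$

### 1.3. Translation functors

Let $\operatorname{wt}(\mu)$ be the formal sum of $\mathbf e_x$ for each $\mathsf v$ and $-\mathbf e_x$ for each $\mathsf w$, where $x$ is the vertex of the letter. Two weights have the same central character, up to $\tau$, exactly when they have the same $\operatorname{wt}$; see [CW12, Chapter 2].

Accordingly $\mathcal F=\bigoplus_\gamma\mathcal F_\gamma$. Derived parabolic induction respects central characters, so $H^i(\mu)\in\mathcal F_{\operatorname{wt}(\mu)}$. For an alternating word, $\operatorname{wt}$ records the core.

For adjacent vertices $x,x+1$, define on $\mathcal F_\gamma$

$$F_x=\operatorname{pr}_{\gamma-\mathbf e_x+\mathbf e_{x+1}}(V\otimes-),\qquad E_x=\operatorname{pr}_{\gamma+\mathbf e_x-\mathbf e_{x+1}}(V^*\otimes-).$$

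In type $B$ define also $t=\operatorname{pr}_\gamma(V\otimes-)$. These functors are exact, $E_x$ and $F_x$ are biadjoint, and $t$ is self-adjoint. In type $B$ they are the functors that realize the coideal subalgebra in [BW18].

### 1.4. Cap diagrams

**Definition 1.2.** A *diagram* of atypicality $k$ consists of the following data.

1. A core, with $m-k$ vertices marked $\mathsf v$ and $n-k$ vertices marked $\mathsf w$. In type $D$ the vertex $0$ is not marked $\mathsf w$.
2. A set of $k$ non-crossing caps $(x,y)$, $x<y$, joining $2k$ distinct non-core vertices. The remaining non-core vertices are *free*, and none of them lies under a cap.
3. In types $B$ and $D$, dots on some of the caps. A dotted cap lies under no other cap, has no free vertex to its left, and does not begin at $0$.
4. In type $D$, a sign, if the vertex $0$ is free.

We quote the known description of the indecomposable projectives. In type $A$ it is due to Brundan [Br03]; see [BS12] for the diagrams. In types $B$ and $D$ it is due to Gruson and Serganova [GS10, GS13], with dotted caps standing for the tail of their weight diagrams; see also [ES17].

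**Proposition 1.3.** *The simple modules $L(D)$ of $\mathcal F$ are indexed by the diagrams, and their projective covers $P(D)$ satisfy the following.*

1. *Let $D'$ arise from $D$ by interchanging a core vertex with an adjacent non-core vertex, neither being the vertex $0$ of type $D$. Then the translation functor effecting this change of core sends $P(D)$ to $P(D')$.*
2. *Let $D'$ arise from $D$ by replacing an undotted cap $(x,x+1)$ with the marks $\mathsf v$ at $x$ and $\mathsf w$ at $x+1$. Then $F_xP(D')=P(D)$.*
3. *Let $D,D'$ differ only by the dot on a cap beginning at $x$. In type $B$, if $x=\frac12$, then $tP(D)=P(D')$. In type $D$, if $x=1$, then $E_0F_0P(D)=P(D)\oplus P(D')$.*

The indexing is as follows. Take the distinguished Borel subgroup in type $A$, and the mixed one of [GS10] in types $B$ and $D$. The highest weight of $L(D)$ has the core of $D$. It has one pair at the left end of each undotted cap, and one pair at the smallest vertex for each dotted cap.

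In type $B$, if a cap begins at $\frac12$, then $s_{1/2}$ begins with $\mathsf w$ exactly when that cap is dotted. In type $D$, the *sign* of a word with $s_0=\emptyset$ is the product of the signs of the labels of its letters $\mathsf v$. The sign of $D$ is that of its highest weight. The automorphism $\tau$ reverses signs and fixes the modules $L(D)$ without sign.

### 1.5. The main theorem

Let $\mu$ be an alternating word with the same core as $D$. For each end $x$ of a cap put

$$\pi(x)=\sum_{z<x}k_z+\tfrac12k_x-\tfrac12\,\#\{\text{ends of caps }z<x\},$$

except that $\pi(0)=0$ in type $D$.

A sign $\sigma$ is *allowed* at $x$ if $s_x=A^\sigma_{k_x}$. Thus both signs are allowed if $s_x$ is empty. We also allow both signs at the vertex $0$ of type $D$. For a cap $c=(x,y)$ define

$$d_c=\begin{cases}\pi(y)-\pi(x)&\text{if $c$ is undotted,}\\ \pi(y)+\pi(x)&\text{if $c$ is dotted,}\end{cases}\qquad\quad \phi_c=\sum_{(\sigma_x,\sigma_y)}q^{\sigma_x\pi(x)+\sigma_y\pi(y)} .$$

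The sum is over allowed signs at $x$ and $y$ which are opposite if $c$ is undotted, and equal if $c$ is dotted. Each summand is therefore $q^{\sigma_yd_c}$.

**Theorem 1.4.** *Let $B$ and $\mu$ be arbitrary, and let $D$ be a diagram. Suppose that*

- *$\mu$ is alternating and has the same core as $D$;*
- *$d_c\ge0$ for every cap $c$ of $D$;*
- *if $D$ has a sign, then $s_0=\emptyset$ and $\mu$ has the same sign.*

*Then*

$$\sum_{i}\,[H^i(\mu):L(D)]\,q^i=q^{\ell(\mu)}\prod_c\phi_c .$$

*In all other cases $L(D)$ occurs in no $H^i(\mu)$.*

The proof is completed in Chapter 4.

**Example 1.5.** Take $GL(2|2)$ and the word $\mathsf v_1\mathsf w_0\mathsf v_0\mathsf w_1$, which is the highest root for $\mathbf b=(0,1,0,1)$. Here $\ell=0$, $s_0=A_1^-$ and $s_1=A_1^+$.

The diagram $\{(0,1),(-1,2)\}$ gives $q^{1/2}(q^{1/2}+q^{-1/2})=1+q$. The diagrams $\{(-1,0),(1,2)\}$, $\{(-1,0),(-2,1)\}$ and $\{(1,2),(0,3)\}$ each give $1$, and all others give $0$. So $H^1$ is simple, although $\mu+\rho$ is regular dominant. The four factors of $H^0$ are those of $\mathfrak{psl}(2|2)$ and its three outer derivations.

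**Example 1.6.** Take $SOSp(5|4)$, $\mathbf b=(1,0,1,0)$ and $\mu=0$. Then $s_{1/2}=A_2^-$ and $\ell=4$. The caps must be $(\frac12,\frac32)$ and $(\frac52,\frac72)$, and the second must be dotted. The trivial module has multiplicities $1+q^3$, the natural module has multiplicities $q^3+q^6$, and nothing else occurs.

## Chapter 2. Reflection and translation of line bundles

In this chapter we show that the cohomology depends only on the strings, and we compute the action of the translation functors in these terms. We use the normalizations

$$Y(\mu)=q^{-\ell(\mu)}R\operatorname{Ind}_B^G\mathbb C_\mu,\qquad h(D,X)=\sum_i[H^i(X):L(D)]\,q^i .$$

Note that $h(D,X)$ is the Poincaré polynomial of $R\operatorname{Hom}(P(D),X)$.

### 2.1. Reflections

**Lemma 2.1.** *If $\mu$ is not alternating, then $Y(\mu)=0$. Otherwise $Y(\mu)$ depends only on the strings of $\mu$ and, when it is defined, on the sign of $\mu$. Changing the sign twists $Y(\mu)$ by $\tau$.*

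*Proof.* We induce in stages through a minimal parabolic subgroup.

Consider two adjacent letters of the same kind. The Levi factor is $GL(2)$. By Bott's theorem for $\mathbb P^1$, the complex $Y(\mu)$ is zero if their labels agree. If the labels differ, it is unchanged by interchanging the letters, because the shift in degree is absorbed by $\ell$.

Consider two adjacent letters of different kinds with different labels. The Levi factor is $GL(1|1)$, and the two orders induce the same typical simple module. So the letters can again be interchanged.

Consider the last letter in types $B$ and $D$. If the Levi factor is $SO(3)$, $SOSp(1|2)$ or $Sp(2)$, then $Y(\mu)$ is unchanged by negating the label, and is zero if the label is $0$. The remaining case is a last letter $\mathsf v$ in type $D$. Then $\tau$ can be chosen to preserve $B$ and negate this label.

The rightmost letter with label $-x$ can be moved to the end and given the label $x$, and this preserves $s_x$. So we can make all labels non-negative and then sort the word by labels. The claims follow. If $s_0\ne\emptyset$ in type $D$, the word can be made to end in $\mathsf v_0$, so $Y(\mu)$ is $\tau$-invariant. ∎

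### 2.2. Translation rules

We denote a word by the pair $(s_x,s_{x+1})$, the other strings being fixed. We write $\theta\mu\rightsquigarrow\sum q^a\nu$ if $\theta Y(\mu)$ is an iterated extension of the complexes $q^aY(\nu)$, which we call its *terms*. We write $(C,C)$ for a word in which both vertices are core vertices.

**Lemma 2.2.** *In (a) and (b), assume that $x$ is not the vertex $0$ of type $D$.*

(a) *Let $\theta\in\{E_x,F_x\}$ move a core vertex from $x$ to $x+1$. Then $\theta(C_0,\emptyset)\rightsquigarrow(\emptyset,C_0)$, and*
$$\theta(C_r,A_k^\sigma)\rightsquigarrow q^{\sigma(r+k-1)/2}(A^\sigma_{r+1},C_{k-1})\quad(k\ge1),$$
$$\theta(C_r,\emptyset)\rightsquigarrow\sum_{\sigma=\pm}q^{\sigma r/2}(A_r^\sigma,C_0)\quad(r\ge1).$$
*The rules for moving a core vertex from $x+1$ to $x$ are obtained by interchanging the two entries and inverting $q$.*

(b) *If $k+l\ge1$, then $E_x(A_k^{-\sigma},A_l^\sigma)\rightsquigarrow q^{\sigma(k+l-1)/2}(C,C)$. For any other two strings of even length, $E_x$ gives no terms.*

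(c) *In type $B$, at the vertex $\frac12$, we have $t(A_k^\sigma)\rightsquigarrow q^{\sigma k}(A_k^{-\sigma})$.*

(d) *In type $D$, at the vertices $0,1$, the functor $E_0$ gives no terms on $(\emptyset,\emptyset)$, and*
$$E_0(A_k^-,A_l^\sigma)\rightsquigarrow q^{\sigma(k+(l-1)/2)}(C,C)\quad(l\ge1),$$
$$E_0(A_k^-,\emptyset)\rightsquigarrow\sum_{\sigma=\pm}q^{\sigma(k-1/2)}(C,C)\quad(k\ge1).$$

(e) *In type $D$, at the vertices $0,1$,*
$$E_0F_0(C_p,A_k^\sigma)\rightsquigarrow(C_p,A_k^\sigma)+q^{\sigma(2p+k)}(C_p,A_k^{-\sigma})\quad(k\ge1\text{ or }p=k=0),$$
$$E_0F_0(C_p,\emptyset)\rightsquigarrow(q^p+q^{-p})\sum_{\sigma=\pm}q^{-\sigma(p-1/2)}(C_{p-1},A_1^\sigma)\quad(p\ge1).$$

*Proof.* By the tensor identity, the terms are $q^{\ell(\nu)-\ell(\mu)}Y(\nu)$, where $\nu-\mu$ is a weight of $V$ or $V^*$ and $\operatorname{wt}(\nu)$ is as prescribed. For $F_x$, the word $\nu$ arises by moving a $\mathsf v$ from the vertex $x$ to $x+1$, or a $\mathsf w$ from $x+1$ to $x$. For $E_x$ the moves are the opposite ones. The moved letter keeps its place in the word.

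By Lemma 2.1, we may choose any word with the given strings, and we may discard every $\nu$ that is not alternating.

For (a) and (b) we take all labels non-negative in types $B$ and $D$. Suppose that the moved letter is preceded by $i$ and followed by $j$ letters of its own kind on the vertices $x,x+1$. Then $\ell(\nu)-\ell(\mu)$ is $(i-j)/2$ for $F_x$ and $(j-i)/2$ for $E_x$. Hence each of the following operations turns a correct list of terms into another one, with $q$ inverted:

- reversing the word;
- interchanging $\mathsf v$ with $\mathsf w$, and $E$ with $F$;
- interchanging the two vertices, and $E$ with $F$.

(a) It suffices to treat $\theta=F_x$, $s_x=(\mathsf{vw})^r\mathsf v$ and $s_{x+1}=(\mathsf{wv})^k$. If $k\ge1$, write $s_{x+1}$ before $s_x$. A moved $\mathsf v$ lands behind the final $\mathsf v$ of $s_{x+1}$. Moving any $\mathsf w$ of $s_{x+1}$ but the first leaves $\mathsf{vv}$ behind. So only the first letter can move, and $(i,j)=(0,r+k-1)$. If $k=0$, only the first and last letters of $s_x$ can move.

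(b) Write $s_x$ before $s_{x+1}$. In $(A_k^-,A_l^+)$ only the very first letter can move, and $(i,j)=(0,k+l-1)$. In $(A_k^-,A_l^-)$ with $k,l\ge1$ no letter can move. Reversal gives the other cases.

(c) Take positive labels and put $s_{1/2}$ last. If $k=0$, only the zero weight of $V$ contributes. Let $k\ge1$.

The weights $0,\pm\varepsilon_{m+n}$ span a $B$-subquotient of $V$, which is the natural module of the last rank one Levi factor. On that factor $\mu$ induces a shift of the trivial module. Together, therefore, these three weights contribute a shift of a single $Y(\nu)$ whose last letter lies on $\frac32$. The projection kills it.

The other terms negate the label of some other letter of $s_{1/2}$, which moves that letter to the end of the string. The result is alternating only for the first letter. Then $\ell$ changes by $k$ if this letter is $\mathsf v$, and by $-k$ if it is $\mathsf w$.

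For (d) and (e), suppose that the first of the letters on the vertices $0,1$ passes between the labels $0$ and $\pm1$. Let there be $i$ other letters of its kind on $0$, and $j$ on $1$. Raising its label by one changes $\ell$ by $-(i+j/2)$ if it is $\mathsf v$, and by $i+(j+1)/2$ if it is $\mathsf w$.

(d) The case $k=0$ is as in (b). If $k\ge1$, insert $s_1$, with label $1$, directly behind the first letter of $s_0=(\mathsf{wv})^k$. Then no $\mathsf v$ can move to $0$, and only the first $\mathsf w$ can leave $0$. It either gets the label $1$ and goes to the front of $s_1$, or gets the label $-1$ and goes to the end of $s_1$. This proves (d).

The same argument, with $s_1=(\mathsf{vw})^{k-1}\mathsf v$, gives
$$E_0(A_{p+1}^-,C_{k-1})\rightsquigarrow\sum_{\sigma=\pm}q^{-\sigma(p+k/2)}(C_p,A_k^\sigma).\tag{2.1}$$

(e) If $k\ge1$, represent $s_1$ by $(\mathsf{wv})^k$ with label $-\sigma$, written before $s_0$. A $\mathsf v$ leaving $0$ lands next to a $\mathsf v$ in $s_1$, whichever label it gets. So only the first letter moves, and
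$$F_0(C_p,A_k^\sigma)\rightsquigarrow q^{\sigma(p+k/2)}(A_{p+1}^-,C_{k-1}).$$
If $k=0$ and $p\ge1$, the last letter of $s_0$ cannot move, since $s_0$ would then end in $\mathsf w$. So $F_0(C_p,\emptyset)\rightsquigarrow(q^p+q^{-p})(A_p^-,C_0)$. In both cases we conclude by (2.1). If $p=k=0$, the single letter moves to the label $\pm1$ and back. ∎

### 2.3. Locality

Let $J$ be a finite interval of vertices. Take all labels non-negative in types $B$ and $D$, and write $\mu=\mu^J\nu$, where $\nu$ consists of the letters on $J$. These letters determine a parabolic subgroup with Levi factor $G_J\times(\text{torus})$. We use two versions:

- $G_J$ is general linear, and $0\notin J$ in type $D$;
- $G_J$ is ortho-symplectic, and $J$ contains the smallest vertex.

In the first version we shift the labels of $G_J$ so that they agree with those of $G$. Let $\mathcal I$ be derived parabolic induction from $G_J$ to $G$, with the character of the torus given by $\mu^J$.

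**Lemma 2.3.** *After a fixed shift of $\mathcal I$, we have $\mathcal IY(\nu')=Y(\mu^J\nu')$ for every word $\nu'$ of $G_J$ lying on $J$. On iterated extensions of shifts of such $Y(\nu')$, the functor $\mathcal I$ commutes with $E_x$ and $F_x$ for $x,x+1\in J$. In the ortho-symplectic version it also commutes with $t$.*

*Proof.* For an even root $\alpha$ outside $G_J$, the sign of $\langle\mu^J\nu'+\rho,\alpha^\vee\rangle$ does not depend on $\nu'$. So the first claim is transitivity of induction.

For the second, filter $V$ by Levi modules and apply the tensor identity. The one-dimensional pieces outside $G_J$ give the wrong $\operatorname{wt}$. When $G_J$ is general linear and $G$ is not, both the natural module of $G_J$ and its dual occur. One of them gives the required functor. The other gives $E_{-x-1}$ or $F_{-x-1}$, which kills every $Y(\nu')$. ∎

## Chapter 3. A splitting theorem

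In this chapter we study words all of whose letters lie on an interval of core vertices. We put $e_j=2j-1$ in type $A$, and $e_j=4j-1$ in types $B$ and $D$.

### 3.1. Koszul complexes

There is an isomorphism of graded algebras $H^*(G,\mathbb C)\cong\mathbb C[\mathfrak g_{\bar1}]^{G_{\bar0}}$, compatible with restriction [BKN10, §2.5]. Let $z_j$ be the invariant $\xi\mapsto\operatorname{tr}(\xi^{e_j+1}|V_{\bar0})$, and put

$$K_N=\bigotimes_{j=1}^N\operatorname{Cone}\big(z_j:\mathbb C[-e_j-1]\to\mathbb C\big).$$

The composition factors of $K_N$ are trivial, and its Poincaré polynomial is $\prod_{j\le N}(1+q^{e_j})$.

For a Borel subgroup, $\operatorname{Ext}^*_B(M,\mathbb C_\mu)$ is computed by the complex $\operatorname{Hom}_T(\Lambda^*\mathfrak n\otimes M,\mathbb C_\mu)$. Hence

$$\operatorname{Ext}_B^{>0}(M,\mathbb C_\mu)=0\quad\text{if all weights of $M$ are }\le\mu.\tag{3.1}$$

In particular, each $z_j$ restricts to zero on $B$, and $K_N|_B$ is a direct sum of shifts of $\mathbb C$.

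**Lemma 3.1.** *Let $G'$ be one of $GL(N+1|N)$, $GL(N|N+1)$, $SOSp(2N+3|2N)$, $SOSp(2N+1|2N+2)$, $SOSp(2N+2|2N)$. Let $B'$ be a Borel subgroup such that all composition factors of $R'=R\operatorname{Ind}_{B'}^{G'}\mathbb C$ are trivial. Then $R'\cong K_N$.*

*Proof.* Apply the first fundamental theorem of invariant theory to the factor of $G'_{\bar0}$ with the larger natural module. It identifies $H^*(G',\mathbb C)$ with the adjoint invariants of $\mathfrak{gl}(N)$, $\mathfrak{sp}(2N)$ or $\mathfrak{so}(2N+1)$. So $H^*(G',\mathbb C)$ is the polynomial ring on $z_1,\dots,z_N$. Therefore $R\operatorname{Hom}(\mathbb C,K_N)$ is one-dimensional, spanned by the canonical map $\mathbb C\to K_N$.

A retraction of this map over $B'$ gives a map $K_N\to R'$. By (3.1), it induces an isomorphism on $R\operatorname{Hom}(\mathbb C,-)$. Its cone has only trivial composition factors and receives no nonzero map from any shift of $\mathbb C$. So the cone is zero. ∎

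### 3.2. Full words

Let $J$ be a nonempty finite interval of vertices, containing the smallest vertex in types $B$ and $D$. Fix a core for $G$ whose set of vertices is $J$, and let $N$ be the corresponding atypicality. An alternating word with this core is *full* if all its letters lie on $J$.

**Theorem 3.2.** *Assume that Theorem 1.4 holds in atypicality $N$ for all our groups.*

1. *The complexes $Y(\nu)$ of all full words $\nu$ are isomorphic to one nonzero complex $Y$. All its composition factors are isomorphic to one simple module $S$.*
2. *Let $X$ be obtained from some $Y(\mu)$ by translation functors. Suppose that $X$ is an iterated extension of complexes $q^{a_1}Y,\dots,q^{a_r}Y$. Then $X\cong g\cdot Y$ for some $g\preceq\sum_iq^{a_i}$.*

*Proof.* Apply Theorem 1.4 to a full word $\nu$. In type $A$, the conditions $d_c\ge0$ force every cap to enclose $J$. In types $B$ and $D$, they force every cap to be dotted. In either case a single diagram $D_S$ remains. Put $S=L(D_S)$. Then

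$$h(D_S,Y(\nu))=\prod_{j=1}^N(q^{e_j/2}+q^{-e_j/2}).\tag{3.2}$$

*Step 1: a good word.* Let $\nu_0$ be the full word with all $N$ pairs on the smallest vertex of $J$, arranged as follows.

The long string forms one block. In types $B$ and $D$ the block comes last. In type $B$ its labels are $\frac12$ if it begins with $\mathsf v$, and $-\frac12$ if it begins with $\mathsf w$. The block determines a parabolic subgroup $P$ with Levi factor $L=G'\times(\text{torus})$, where $G'$ is as in Lemma 3.1. The weight $\nu_0$ is that of a character $\chi$ of $L$.

In type $A$, put the other letters $\mathsf v$ before the block with decreasing labels, and the other letters $\mathsf w$ after it with increasing labels. In types $B$ and $D$, put all other letters before the block in decreasing order of their vertices, with positive labels on $\mathsf v$ and negative labels on $\mathsf w$.

With this arrangement only roots of $G'$ contribute to $\ell(\nu_0)$. The block is itself a full word for $G'$. By (3.2), the complexes $R=R\operatorname{Ind}_B^G\mathbb C_{\nu_0}$ and $R'=R\operatorname{Ind}_{B'}^{G'}\mathbb C$ each have only one composition factor up to isomorphism, with the same multiplicities.

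Since $H^0(R')\supset\mathbb C$, the factor of $R'$ is trivial, and the multiplicities are $\prod_j(1+q^{e_j})$. In particular $H^0(R)=S$, so $\nu_0$ is the highest weight of $S$. From (3.1) we obtain

$$R\operatorname{Hom}(S,R)=\mathbb C,\qquad\operatorname{End}(R)=\mathbb C,\qquad\operatorname{Ext}^{>0}(R,R)=0.\tag{3.3}$$

The last two identities follow from the first, because $R$ lies in degrees $\ge0$ and $H^0(R)=S$.

*Step 2: $R\cong S\otimes K_N$.* By weights, $H^*(P,\mathbb C)=H^*(L,\mathbb C)=H^*(G',\mathbb C)$. So $K_N|_P$ is inflated from $G'$. Lemma 3.1 and the tensor identity give

$$R=R\operatorname{Ind}_P^G(\chi\otimes R')\cong Z\otimes K_N,\qquad Z=R\operatorname{Ind}_P^G\chi .$$

Comparing multiplicities by the Künneth formula gives $Z=S$.

*Step 3: splitting.* Let $X$ be obtained from some $Y(\mu)$ by translation functors, and suppose that all its composition factors are $S$.

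The complex $K_N$ splits over every Borel subgroup. Tensoring with it preserves each $\mathcal F_\gamma$, so it commutes with translation functors. Hence $X\otimes K_N$ is a direct sum of shifts of $X$, and $X$ is one of the summands.

On the other hand, refine the canonical truncations of $X$ by composition series and tensor with $K_N$. By Step 2, this builds $X\otimes K_N$ by successively attaching complexes $R[-i]$ with $i$ weakly increasing. The attaching maps lie in $\operatorname{Ext}^{>0}(R,R)=0$. So $X\otimes K_N$ is a direct sum of shifts of $R$. By the Krull–Schmidt property, so is $X$.

Taking $X=Y(\nu)$ and using (3.2) proves (1). For (2), we now know that $X\cong g\cdot Y$. By (3.3), $R\operatorname{Hom}(S,Y)$ is one-dimensional. The long exact sequences for $R\operatorname{Hom}(S,-)$ then give $g\preceq\sum q^{a_i}$. ∎

## Chapter 4. Proof of the main theorem

We prove Theorem 1.4 by induction on the atypicality, for all groups at once.

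By Lemma 2.1 and §1.3, we may assume that $\mu$ is alternating and has the core of $D$. In atypicality $0$, Lemma 2.1 lets us make $\mu+\rho$ dominant. Penkov's theorem [Pe90] then says that $Y(\mu)$ is the typical simple module with highest weight $\mu$, as required.

From now on $D$ has a cap. In types $B$ and $D$ we take all labels non-negative, after applying $\tau$ to $\mu$ and $D$ if necessary.

### 4.1. Removing a cap

Let $c=(x,y)$ be the cap with the smallest right end. There are three cases, and the first is to be settled before the other two.

- **(I)** The cap $c$ is undotted, and $x$ is not the vertex $0$ of type $D$. Put $J=[x,y]$, with $G_J$ general linear.
- **(II)** The type is $D$ and $x=0$. Put $J=[0,y]$, with $G_J$ ortho-symplectic.
- **(III)** The cap $c$ is dotted. Put $J=\{z\le y\}$, with $G_J$ ortho-symplectic.

In each case $x$ and $y$ are the only non-core vertices of $J$. Write $\mu=\mu^J\nu$ as in §2.3.

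We define a composite $\Theta$ of translation functors. In case (III) only, it first moves the left end of $c$ leftwards past the core vertices, to $\frac12$ in type $B$ or to $1$ in type $D$, and applies $t$ or $E_0F_0$ respectively. In all cases, it then moves the right end leftwards until the two ends are adjacent, and applies the functor $E$ at these two vertices.

Let $D'$ be $D$ with $c$ deleted and $J$ filled with the resulting core. By Proposition 1.3 and adjunction,

$$h(D',\Theta X)=\begin{cases}h(D,X)+h(D^\circ,X)&\text{in case (III), type }D,\\ h(D,X)&\text{otherwise.}\end{cases}\tag{4.1}$$

Here $D^\circ$ is $D$ with the dot on $c$ removed. We write $c^\circ$ for the undotted cap. Let $\Phi=\phi_c+\phi_{c^\circ}$ in the first case of (4.1), and $\Phi=\phi_c$ in the second.

**Lemma 4.1.** *If $\nu$ has no pair, then $d_c=-\frac12$ and $h(D,Y(\mu))=0$. Otherwise $d_c\ge0$, and $\Theta\nu\rightsquigarrow\sum q^{a_i}\nu_i$ for full words $\nu_i$ of $G_J$ with $\sum q^{a_i}\preceq\Phi$.*

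*Proof.* Let $\nu$ have $p$ pairs to the left of $x$ and $r$ pairs strictly between $x$ and $y$. In the cases (I), (II), (III) respectively, $d_c$ equals

$$r+\frac{k_x+k_y-1}2,\qquad r+k_0+\frac{k_y-1}2,\qquad 2p+r+\frac{3k_x+k_y-1}2.\tag{4.2}$$

This gives the claims about $d_c$. If there is no pair, the last step of $\Theta$ has no terms, so $h(D,Y(\mu))=0$.

Now follow the terms through Lemma 2.2. To each intermediate word attach the polynomial $\phi$ of the current cap, defined as in §1.5.

In rule (a), a term with sign $\sigma$ at the moving end has coefficient $q^{\sigma(\pi-\pi')}$, where $\pi$ and $\pi'$ are the values at that end before and after the move. Each sign allowed before the move is allowed in exactly one term. The value of $\pi$ at the other end does not change. Hence $\phi$ of a word equals the sum of $q^a\phi$ over its terms.

In rule (c), the same sum, taken for the undotted cap, equals $\phi$ of the original word for the dotted cap. In rule (e), it equals the sum of the dotted and undotted polynomials of the original word.

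Finally, in rules (b) and (d) the coefficients of the terms add up to $\phi$, unless both strings are empty. In that event there are no terms, and $\phi=q^{1/2}+q^{-1/2}\succeq0$. ∎

Assume from now on that $\nu$ has a pair. The full words $\nu_i$ have smaller atypicality than $\mu$, so Theorem 3.2 applies to $G_J$. Together with Lemma 2.3 it gives

$$\Theta Y(\mu)\cong g\cdot Y(\mu'),\qquad g\preceq\Phi.\tag{4.3}$$

Here $\mu'$ is $\mu^J$ followed by a full word, and $g$ depends only on $\nu$ and $c$.

Passing from $(\mu,D)$ to $(\mu',D')$ removes one pair and two cap ends from $J$. So it changes neither $\pi$ nor the allowed signs at the other cap ends. By induction, $H'=h(D',Y(\mu'))$ equals $\prod_{c'\ne c}\phi_{c'}$ if the remaining conditions of Theorem 1.4 hold, and is zero otherwise. By (4.1) and (4.3),

$$h(D,Y(\mu))=fH',\tag{4.4}$$

where $f$ depends only on $\nu$ and $c$. Namely $f=g$, except in case (III) of type $D$. There $f=g-f^\circ$, where $f^\circ$ is the factor for $c^\circ$, known from case (I).

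**It remains to prove that $f=\phi_c$.** For this we may take $G=G_J$, $\mu=\nu$ and $D'=D_S$, so that $H'\neq0$. Both $H'$ and $fH'$ have non-negative coefficients. Hence

$$f(1)>0\quad\text{or}\quad f=0.\tag{4.5}$$

Call the situation *special* if we are in case (III) of type $D$ and no pair lies on $[x,y]$.

**Lemma 4.2.** *Outside the special situation, either $f=\phi_c$, or else $f=0$ and $\phi_c=q^{1/2}+q^{-1/2}$.*

*Proof.* In case (III) of type $D$ we have $f^\circ=\phi_{c^\circ}$. So in all cases (4.3) gives $f=\phi_c-(1+q)Q$ with $Q\in\mathbb N[q^{\pm1/2}]$.

Suppose that $Q\ne0$. Since $\phi_c(1)\le2$, (4.5) forces $f=0$ and $\phi_c(1)=2$. Thus $Q$ is a monomial and $q^{d_c}+q^{-d_c}=(1+q)Q$, so $d_c=\frac12$. ∎

### 4.2. The case of one pair

Suppose that $\phi_c=q^{1/2}+q^{-1/2}$. By (4.2), the word $\nu$ has exactly one pair. This pair lies on a core vertex between $x$ and $y$, or on the vertex $0$ in case (II).

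**Lemma 4.3.** *In this situation $f\ne0$.*

*Proof.* For $G_J$, the diagram $D$ has the single cap $c$, and $f=h(D,Y(\nu))$. By Lemma 2.2(a), moving a bare core vertex past an empty cap end does not change this polynomial.

Suppose that the pair lies on $0$. We may then assume $y=1$, and by (4.4) we may pass to $SOSp(2|2)$ and the word $\mathsf w_0\mathsf v_0$. This is the weight $0$, so its complex is nonzero. By Lemma 4.1, no diagram other than $D$ contributes. Hence $f\ne0$.

Suppose that the pair lies on a core vertex $z$. We may assume $y=z+1$. Let $G_1$, equal to $GL(2|1)$ or $GL(1|2)$, be the general linear factor for the interval $\{z,z+1\}$.

Over $G_1$, the words $(C_1,\emptyset)$ and $(\emptyset,C_1)$ are weights of characters of $G_1$, so their complexes are nonzero. By Lemmas 4.1 and 4.2, the cohomology of each is one simple module, occurring once in each of two consecutive degrees. The cap of this module encloses the core vertex.

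Let $\theta$ move the core vertex from $z$ to $z+1$. Let $L'$ and $L''$ be the simple $G_1$-modules with core vertex $z+1$ and with caps $(z-1,z)$ and $(z,z+2)$ respectively. Up to shifts,

- $\theta Y(C_1,\emptyset)$ is the cone of a map $L'[-2]\to L'$;
- $Y(\emptyset,C_1)$ is the cone of a map $L''[-2]\to L''$;
- $Y(A_1^+,C_0)$ has no composition factors other than $L'$ and $L''$.

Let $D_1$ be $D$ with $z$ and $z+1$ interchanged, so that its cap is $(x,z)$. Let $\mathcal I$ be induction from $G_1$ as in Lemma 2.3, and put $\Psi=R\operatorname{Hom}(P(D_1),\mathcal I(-))$. The values of $\Psi$ are bounded complexes. So $\Psi$ kills the cone of a map $L[-2]\to L$ only if it kills $L$.

By Lemma 4.1, $\Psi$ kills $Y(\emptyset,C_1)$, and hence $L''$. By Lemma 4.2, it does not kill $Y(A_1^+,C_0)$, for which $\phi$ is a monomial. So $\Psi$ does not kill $L'$, and therefore does not kill $\theta Y(C_1,\emptyset)$. This says that $f\ne0$. ∎

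### 4.3. The special situation

Here $\nu$ has $p\ge1$ pairs, all to the left of $x$. We have $d_c=2p-\frac12$, $\phi_c=q^{d_c}+q^{-d_c}$ and $f^\circ=0$. Since $f=g\preceq\Phi$ and $\Phi(1)=4$, the integer $f(1)$ is even.

Suppose first that some pair lies on a vertex other than $0$. Move $x$ leftwards until it has passed one core vertex that is not bare. Lemma 2.2(a) gives two terms. Neither is special, so they contribute $q^{d_c}H'$ and $q^{-d_c}H'$.

The long exact sequence gives $fH'\preceq\phi_cH'$, so $f(1)\le2$. The connecting maps cannot all be bijective, because $2d_c\ne1$. So $f\ne0$, and hence $f(1)=2$. There is then no cancellation, and $f=\phi_c$.

Suppose now that all pairs lie on $0$. Move the bare core vertices to the right of $y$. By (4.4), we may pass to $SOSp(2p+2|2p)$ and the weight $0$.

By Lemma 4.1, the cap with the smallest right end of any contributing diagram is dotted. By (4.4) and Theorem 3.2(1), the rest of the diagram is then determined. So there is only one composition factor up to isomorphism, and it is trivial because $H^0\supset\mathbb C$.

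Lemma 3.1 now applies. Since $\ell(0)=\frac12(2p^2+p)=\frac12\sum_{j\le p}e_j$, it gives

$$fH'=\prod_{j=1}^p(q^{e_j/2}+q^{-e_j/2}).$$

By (3.2), $H'$ is the same product over $j\le p-1$. Hence $f=q^{e_p/2}+q^{-e_p/2}=\phi_c$.

This completes the proof of Theorem 1.4. ∎

### 4.4. Consequences

The characters of the modules $L(D)$ are known [Se96, Br03, GS10], so Theorem 1.4 gives the character of every $H^i(\mu)$. For $i=0$, this is the character of the maximal finite-dimensional quotient of the Verma module, for an arbitrary Borel subalgebra.

Bott's vanishing criterion takes the following form.

**Corollary 4.4.** *All cohomology groups of $\mathcal L_\mu$ vanish if and only if $\mu$ is not alternating.*

*Proof.* One direction is Lemma 2.1. For the other, let $\mu$ be alternating and use induction on the atypicality, the typical case being known.

Let $z$ be the largest vertex carrying a pair, and let $y$ be the first non-core vertex after $z$. If there is a non-core vertex to the left of $y$, join the last such vertex to $y$ by an undotted cap. Otherwise join the first two non-core vertices by a dotted cap.

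In either case the interval $J$ of this cap contains a pair, and $\phi_c\ne0$. Hence $g\ne0$ in (4.3). Since $Y(\mu')\ne0$ by induction, $Y(\mu)\ne0$. ∎

By Frobenius reciprocity, the Borel–Weil–Bott problem is equivalent to computing the $\mathfrak n$-homology of the projective modules; see [GS13, Co16]. We therefore also obtain an analogue of Kostant's theorem.

**Corollary 4.5.** *For every Borel subgroup, the multiplicity of the weight $\mu$ in $H_i(\mathfrak n,P(D))$ equals $[H^i(\mu):L(D)]$, and is thus given by Theorem 1.4. Its sum over $i$ is zero or a power of $2$.*

*Proof.* We have $\operatorname{Hom}_G(P(D),H^i(\mu))=\operatorname{Ext}^i_B(P(D),\mathbb C_\mu)=\operatorname{Hom}_T(H_i(\mathfrak n,P(D)),\mathbb C_\mu)$, and each $\phi_c(1)$ is $0$, $1$ or $2$. ∎
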